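# Continuous symmetry breaking for spin O(N) models with hard constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rigorous proofs of magnetic order for spins with a continuous symmetry depend heavily on the form of the interaction. They do not cover the model whose only rule is that neighbouring spins make a small angle, that is, a uniformly random Lipschitz map from $\mathbb Z^d$ to a sphere. We show that this model is spontaneously magnetized for all $d\ge3$ and all numbers $N\ge2$ of spin components. The result follows from an infrared bound that needs no smoothness, convexity or positive definiteness of the interaction. The bound also gives order at low temperature for general nearest-neighbour potentials that favour alignment. Finally, we show that the ordered state is massless: block magnetizations at scale $R$ have mean square fluctuation of exact order $R^{2-d}$.

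## 1 Introduction

The breaking of a continuous symmetry is a basic phenomenon of statistical mechanics. In the standard model, each site $x\in\mathbb Z^d$ carries a unit vector $s_x\in\mathbb R^N$, and a configuration has weight
$$\prod_{x\sim y}w(s_x\cdot s_y).$$
For $d\ge3$, the spins are expected to align over long distances whenever $w$ is concentrated near $1$. The shape of $w$ should not matter.

It does matter in the available proofs. Fröhlich, Simon and Spencer [8] treated $w(t)=e^{\beta t}$ by Gaussian domination. Their method extends to other positive definite kernels, including models of liquid crystals [3, 5, 7]. Balaban's renormalization programme, begun in [4], expands around a Gaussian field. The methods of [9, 13] need an abelian symmetry, and that of [10] needs a special quenched disorder.

The simplest model outside the reach of these methods has the weight
$$w(t)=\mathbf 1\{t>\cos\theta\},\qquad 0<\theta<\pi. \tag{1}$$
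All configurations in which neighbours make an angle below $\theta$ are equally likely. There is no quadratic term to expand around. The kernel is not positive definite either, since it is constant near the diagonal without being constant.

In the plane, this model was studied by Patrascioiu and Seiler [16] and Aizenman [1]; see also [15] and the survey [18]. Its real-valued analogue is localized in sufficiently high dimension [17]. For $N\ge3$ we know of no earlier proof of symmetry breaking, for any angle or dimension. We will prove it for all $N\ge2$ and $d\ge3$ when $\theta$ is below an explicit constant independent of $N$.

### 1.1 An infrared bound based on diagonal reflections

No edge of $\mathbb Z^d$ jumps over a coordinate plane $x_i=0$ or a diagonal plane $x_i=\pm x_j$. Reflection positivity in these planes therefore places no condition on $w$. It implies that the Fourier transform of the two-point function is a mixture of Poisson kernels in the normal direction. Aizenman and Duminil-Copin [2, Section 5] used such representations, along both axes and diagonals, to refine the classical infrared bound for Ising and $\varphi^4$ models. We use them to obtain an infrared bound where Gaussian domination is unavailable.

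The difficulty is that a cubic torus is reflection positive in the coordinate planes, while a diagonal plane calls for a rotated torus. Different tori could select different phases, and we have no correlation inequality to exclude this. We solve the problem by adding a small long-range interaction. It leaves room for further perturbations of either sign that preserve reflection positivity. Since the pressure does not depend on the orientation of the torus, inequalities can then be transferred from one torus to the other. The added interaction is removed at the end.

### 1.2 Organization

Section 2 fixes notation and recalls reflection positivity. Section 3 constructs a Gibbs measure. The main results are stated in Section 4 under a general smallness assumption, which Section 5 verifies for hard constraints and for low temperatures. Section 6 discusses what remains open. The longer proofs are in the appendices.

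## 2 Spin models and reflection positivity

Throughout, $d\ge3$ and $N\ge2$. We write $\sigma$ for the uniform probability measure on the unit sphere of $\mathbb R^N$ and for its products.

**Assumption 1.** The function $w:[-1,1]\to[0,1]$ is lower semicontinuous and $w(1)>0$.

We use two orthogonal frames: the *cubic* frame $\{e_1,\dots,e_d\}$ and the *rotated* frame $\{e_1+e_2,e_1-e_2,e_3,\dots,e_d\}$. For a frame $\mathcal F$, set
$$B_n=\{x\in\mathbb Z^d:0\le x\cdot u<n|u|^2\text{ for all }u\in\mathcal F\},\qquad T_n=\mathbb Z^d/\langle 2nu:u\in\mathcal F\rangle .$$
The box $B_{2n}$ is a fundamental domain of the torus $T_n$. For $v\in\mathcal F$, the reflection $r_vx=x-2(x\cdot v)v/|v|^2$ acts on $T_n$. It fixes the planes $x\cdot v=0$ and $x\cdot v=n|v|^2$ pointwise. An edge changes $x\cdot v$ by at most one, so these planes cut $T_n$ into two halves.

For a torus $T$, an even function $J\in\ell^1(\mathbb Z^d)$ and $h\in\mathbb R$, let $\mu_{T,J,h}$ have $\sigma$-density
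$$\frac1{Z_T(J,h)}\prod_{x\sim y}w(s_x\cdot s_y)\,\exp\Big\{\sum_{x\in T}\sum_{z\in\mathbb Z^d}J(z)\,s_x\cdot s_{x+z}+h\sum_{x\in T}s_x^1\Big\}.$$
Here $s_x^i$ is the $i$th component of $s_x$. The model of interest has $J=0$. We put $p_T(J,h)=|T|^{-1}\log Z_T(J,h)$. The pressure $p(h)=\lim_np_{T_n}(0,h)$ exists by Lemma 1 in Appendix B.

Confining all spins to a small cap shows that $Z_T(0,0)\ge\kappa^{-|T|}$ for some $\kappa<\infty$. Hence, for $\|J\|_1\le1$ and $F\ge0$,
$$\mathrm E_{T,J,0}F\le(e^2\kappa)^{|T|}\int F\prod_{x\sim y}w(s_x\cdot s_y)\,d\sigma. \tag{2}$$

An $r_v$-invariant measure on spin configurations is *reflection positive for $v$* if $\mathrm E[F\cdot(F\circ r_v)]\ge0$ for all bounded real $F$ depending on one closed half of the torus. A bounded function $G:\mathbb Z^d\to\mathbb R$ is *$v$-positive* if it is even and $r_v$-invariant, and the matrix
$$\big(G(x-r_vy)\big)_{x\cdot v\ge0,\;y\cdot v\ge0}$$
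is positive semidefinite.

**Example 1.** Let $D(k)=2\sum_i(1-\cos k_i)$. For $a>0$, let $g_a$ have Fourier transform $1/(a+D)$. It is a multiple of the Green function of a random walk with killing, and $\|g_a\|_1=1/a$. Let $H(x,z)$ be the probability that the walk from $x$ first meets the plane $v^\perp$ at $z$. For $x,y$ in the same closed half-space, the strong Markov property and reflection symmetry give
$$g_a(x-r_vy)=\sum_{z,z'\in v^\perp}H(x,z)\,g_a(z-z')\,H(y,z').$$
Since $g_a$ is positive definite, it is $v$-positive for every vector $v$ of either frame.

We also need the *chessboard estimate* [7]; see [5, Section 5]. Consider a translation-invariant measure on a cubic torus $T$ that is reflection positive for $e_1,\dots,e_d$. Suppose that $2R$ divides the side of $T$. Let $\vartheta_b$ carry the cube $\{0,\dots,R\}^d$ to its translate by $Rb$ through successive reflections in faces. For bounded measurable functions $f_b\ge0$ of the spins in that cube,
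$$\mathrm E\prod_b\vartheta_bf_b\le\prod_b\Big(\mathrm E\prod_{b'}\vartheta_{b'}f_b\Big)^{R^d/|T|}. \tag{3}$$

## 3 A Gibbs measure based on a vanishing perturbation

We construct an infinite-volume measure in three steps.

1. For $0<\delta\le1$, set $J_\delta=\delta\sum_{a=1}^\infty2^{-a}g_a$. Then $\|J_\delta\|_1\le\delta$.
2. Let $\mu^\delta$ be a weak limit point of the periodically extended measures $\mu_{T_n,J_\delta,0}$ on cubic tori, with $n$ running through the factorials.
3. Let $\mu$ be a weak limit point of $\mu^\delta$ as $\delta\downarrow0$.

By Example 1 and Lemma 2, the torus measures in step 2 are reflection positive for $e_1,\dots,e_d$. For each $R$ they eventually satisfy (3). The measures $\mu^\delta$ and $\mu$ are invariant under translations, signed permutations of the coordinates, and $O(N)$.

The strength of the interaction will be measured by
$$\varepsilon(w)=\inf_{\lambda>0}\frac1\lambda\Big[\log\sup_{t}\big\{w(t)e^{2\lambda(1-t)}\big\}-\frac{p(0)}d\Big].$$

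**Proposition 1.** *Under Assumption 1, both limits above hold for all bounded measurable local functions. The measure $\mu$ is a Gibbs measure of the model with $J=0$ and $h=0$, and $\mathrm E_\mu|s_0-s_{e_1}|^2\le\varepsilon(w)$.*

*Proof.* Let the event $A$ depend on the spins in $\{1,\dots,R-1\}^d$. Its reflected copies involve disjoint sets of sites. By (2) and (3), its probability is at most $(e^2\kappa)^{R^d}\sigma(A)$. Local marginals thus have uniformly bounded densities, which gives the first claim.

Given the spins outside a finite set $\Lambda$, the conditional densities for $J_\delta$ and for $J=0$ differ by a factor between $e^{-4\delta|\Lambda|}$ and $e^{4\delta|\Lambda|}$. The conditional kernel for $J=0$ is local. So the Dobrushin–Lanford–Ruelle equations hold in the limit.

Finally, Jensen's inequality for $\exp\{\lambda\sum_{x\sim y}|s_x-s_y|^2\}$ yields
$$\lambda d\,\mathrm E_{T,J_\delta,0}|s_0-s_{e_1}|^2\le d\log\sup_t\{w(t)e^{2\lambda(1-t)}\}-p_T(0,0)+2\delta .$$
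Take both limits and optimize over $\lambda$. ∎

## 4 Long-range order

### 4.1 Infrared bound and spontaneous magnetization

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with Haar probability measure $dk$. The *spectral measure* of $\mu$ is the probability measure $\nu$ defined by
$$\mathrm E_\mu[s_0\cdot s_x]=\int e^{ik\cdot x}\,d\nu(k).$$
Write $M_R$ for the average spin in $\{0,\dots,R-1\}^d$. By the ergodic theorem, $M_R$ converges almost surely and in $L^2$ to a tail-measurable vector $M$, and
$$m^2:=\mathrm E_\mu|M|^2=\nu(\{0\}).$$
Set $C_d=1553+d/4$. The following theorem is proved in Appendix A.

**Theorem 1.** *Under Assumption 1, the following hold.*

*(a) Outside $\{0,\pi\}^d$, the measure $\nu$ has a density that is at most*
$$\frac{d\,16^d\,\varepsilon(w)}{\sum_{i=1}^d\sin^2k_i}.$$

*(b) $m^2\ge1-C_d\,\varepsilon(w)$.*

*(c) For every $h>0$, we have $p(h)-p(0)\ge mh$. Consequently, on cubic tori,*
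$$\liminf_{h\downarrow0}\ \liminf_{n\to\infty}\ \mathrm E_{T_n,0,h}[s_0^1]\ge m .$$

Part (c) concerns the unperturbed model, and its last display is the usual definition of spontaneous magnetization. The magnetization is positive under the next assumption.

**Assumption 2.** $C_d\,\varepsilon(w)<1$.

**Remark 1.** Under Assumptions 1–2, condition $\mu$ on the tail event $\{M^1>0\}$. The result is a translation-invariant Gibbs measure at zero field with $\mathrm E[s_0^1]>0$.

**Remark 2.** The proofs of (a) and (b) apply to any probability measure $\sigma$ on the sphere. They therefore cover spins in a projective space or a compact matrix group, embedded in a sphere in the usual way.

### 4.2 A note on spin waves

A broken continuous symmetry should come with massless fluctuations. The next result confirms this, even though $w$ may be discontinuous. It is proved in Appendix C.

**Theorem 2.** *Under Assumptions 1–2, there are constants $0<c<C<\infty$, depending on $d$, $N$ and $w$, such that for all sufficiently large even $R$,*
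$$c\,R^{2-d}\le\mathrm E_\mu|M_R-M|^2\le C\,R^{2-d}.$$

This is the order for the massless Gaussian free field. Summable correlations would give at most $R^{-d}$.

## 5 On hard constraints and low temperatures

We now verify Assumption 2 in two settings.

**Corollary 1.** *Let $w$ be given by (1), with $\theta<C_d^{-1/2}$. For every $N\ge2$, the spontaneous magnetization is at least $(1-C_d\theta^2)^{1/2}$, and the conclusion of Theorem 2 holds.*

*Proof.* We have $\sup_t w(t)e^{2\lambda(1-t)}\le e^{\lambda\theta^2}$. Letting $\lambda\to\infty$ gives $\varepsilon(w)\le\theta^2$. ∎

In three dimensions this covers all $\theta\le1/40$.

**Corollary 2.** *Let $U:[-1,1]\to[0,\infty]$ be upper semicontinuous, with $U(1)=0$ and $\inf_{t\le1-r}U(t)>0$ for every $r>0$. Let $w=e^{-\beta U}$. Then Assumptions 1–2 hold for all large $\beta$, and the spontaneous magnetization tends to $1$ as $\beta\to\infty$.*

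*Proof.* Fix $r,\eta>0$, and put $u=\min\{1,\inf_{t\le1-r}U(t)\}$ and $\lambda=\beta u/4$. Then $w(t)e^{2\lambda(1-t)}\le e^{2\lambda r}$ for all $t$. Choose a cap $A$ such that $U(s\cdot s')\le\eta$ for $s,s'\in A$. Confining the spins to $A$ gives $-p(0)\le\beta d\eta-\log\sigma(A)$. Therefore
$$\limsup_{\beta\to\infty}\varepsilon(w)\le2r+4\eta/u .$$
Let $\eta\downarrow0$ and then $r\downarrow0$. ∎

In particular, every continuous potential whose only minimum is at $t=1$ orders at low temperature.

## 6 Further discussion

For nearest-neighbour interactions on $\mathbb Z^d$ with $d\ge3$, sufficiently strong local alignment forces spontaneous magnetization. It is irrelevant whether the alignment comes from an energy or from a constraint. Three questions are not answered here.

- Does the unperturbed model at zero field have long-range order uniformly over finite tori? We prove order in a vanishing field and in the Gibbs measure $\mu$. We do not exclude coexistence with a disordered state.
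- What is the critical angle in (1)? The constant $C_d$ is surely far from optimal.
- Can the weight depend on the direction of the edge? Our proof uses the full cubic symmetry.

## A Proof of Theorem 1

There are four steps. The first transfers an inequality from rotated tori to the spectral measure $\nu^\delta$ of $\mu^\delta$. The second iterates it to prove (a). The last two deduce (b) and (c). A function on $\mathbb T^d$ is called *$\pi$-periodic* if it is invariant under $\pi\mathbb Z^d$.

### Step 1: Translation inequalities for the spectral measure

Set $v_1=e_1$ and $a_1(k)=\sin^2k_1$. For $2\le i\le d$, set
$$v_i=e_1+e_i,\qquad a_i(k)=\sin^2(k_1+k_i)\,\mathbf 1\{\sin(k_1-k_i)\ne0\}.$$
We claim that, for all $i$, all $\xi\in\mathbb R$ and all $\pi$-periodic Borel functions $\Psi\ge0$,
$$\int a_i\Psi\,d\nu^\delta\le4\int\Psi(k-\xi v_i)\,d\nu^\delta(k). \tag{4}$$
This is an inequality between finite measures on $\mathbb R^d/\pi\mathbb Z^d$, so it suffices to treat continuous $\Psi$. For $i=1$ it follows from Lemmas 2 and 3. By symmetry, only $i=2$ remains. Write $v=e_1+e_2$ and $v'=e_1-e_2$.

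Let $\mathcal P$ be the set of probability measures on $\mathbb T^d$ that are invariant under the reflections of the rotated frame and have a $v$-positive Fourier transform. Let $\mathcal K$ be the space of kernels $K$ whose Fourier transforms are finite sums
$$\widehat K(k)=\sum_{a\in\mathbb N}\frac{P_a\big(\cos(k\cdot v'),\cos k_3,\dots,\cos k_d\big)}{a+D(k)},$$
with real polynomials $P_a$. We first show that
$$\int\widehat K\,d\nu^\delta\le\sup_{\nu'\in\mathcal P}\int\widehat K\,d\nu',\qquad K\in\mathcal K. \tag{5}$$

The kernel $K$ is invariant under the reflections of the rotated frame. It is a finite linear combination of translates of the $g_a$ by vectors in $v^\perp$. Consider the form
$$Q_a(f,f')=\sum_{x,y}f(x)f'(y)\,g_a(x-r_vy)$$
on finitely supported functions on the half-space. It is positive semidefinite and invariant under these translations. By Cauchy–Schwarz, $|Q_a(f,f(\cdot+z))|\le Q_a(f,f)$ for $z\in v^\perp$. Every $g_a$ occurs in $J_\delta$ with a positive coefficient. Hence $J_\delta+\alpha K$ is $v$-positive for some $\alpha>0$.

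Let $\nu'$ be the spectral measure of a limit point of $\mu_{T_n,J_\delta+\alpha K,0}$ on rotated tori. Lemma 2 gives $\nu'\in\mathcal P$. The function $p_T$ is convex in the coupling, and its derivative in direction $K$ is $\sum_zK(z)\,\mathrm E[s_0\cdot s_z]$. With $p(J,h)$ as in Lemma 1, we obtain
$$\alpha\int\widehat K\,d\nu^\delta\le p(J_\delta+\alpha K,0)-p(J_\delta,0)\le\alpha\int\widehat K\,d\nu'.$$
The first inequality uses cubic tori, with Lemma 1(a) for $J_\delta+\alpha K$ and Lemma 1(b) for $J_\delta$. The second uses rotated tori, with Lemma 1(b) for both couplings. This proves (5).

Next we identify functions that the $\widehat K$ approximate uniformly. The functions $1/(a+y)$, $a\in\mathbb N$, span a dense subspace of $C[0,4d]$. Indeed, a measure annihilating them has a Stieltjes transform that is analytic at infinity with zeros accumulating there, so all its moments vanish. By the Stone–Weierstrass theorem, (5) thus extends to all continuous functions on $\mathbb T^d$ that are determined by
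$$\cos(k\cdot v'),\ \cos k_3,\ \dots,\ \cos k_d,\ D(k). \tag{6}$$
These quantities determine $\cos(k\cdot v)$ unless $\cos(k\cdot v')=-1$, because
$$\{1+\cos(k\cdot v)\}\{1+\cos(k\cdot v')\}=(\cos k_1+\cos k_2)^2 .$$

For $\ell\ge1$, consider
$$\Theta(k)=\min\{1,\ell\sin^2(k\cdot v')\}\,\big\{\Psi(k)\sin^2(k\cdot v)-4\Psi(k-\xi v)\big\}.$$
Its first factor is invariant under translations along $v$. Lemma 3 therefore gives $\int\Theta\,d\nu'\le0$ for all $\nu'\in\mathcal P$.

Let $\overline\Theta$ be the average of $\Theta$ over the group generated by the reflections of the rotated frame. Averaging changes none of the integrals against $\nu^\delta$ or $\nu'\in\mathcal P$. Being invariant and $\pi$-periodic, $\overline\Theta$ is determined by $\cos(k\cdot v),\cos(k\cdot v'),\cos k_3,\dots,\cos k_d$. It vanishes where $\cos(k\cdot v')=-1$, so it is determined by (6). The extended form of (5) gives $\int\Theta\,d\nu^\delta\le0$. Letting $\ell\to\infty$ proves (4).

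### Step 2: The infrared bound

Fix $j\le d$, and let $\Psi\ge0$ be continuous, $\pi$-periodic, and a function of $k_1,\dots,k_j$ only. For $\xi\in[0,\pi]^j$, define
$$\Psi_{j+1}(k)=\Psi\Big(k-\sum_{i\le j}\xi_iv_i\Big)\sin^2k_1,\qquad \Psi_i(k)=a_i(k)\,\Psi_{i+1}(k+\xi_iv_i).$$
Applying (4) $j$ times yields
$$\int\Psi_1\,d\nu^\delta\le4^j\int\Psi_{j+1}\,d\nu^\delta .$$
Put $S_i=\xi_1+\dots+\xi_i$. For each $k$ and almost every $\xi$, the indicators in the $a_i$ equal one, and
$$\Psi_1(k)=\Psi(k)\,\sin^2k_1\,\sin^2(k_1+S_j)\prod_{i=2}^j\sin^2(k_1+k_i+S_{i-1}).$$

Now average over uniform $\xi$. Modulo $\pi$, the $S_i$ are independent and uniform, so $\Psi_1(k)$ averages to $2^{-j}\Psi(k)\sin^2k_1$. The vectors $v_1,\dots,v_j$ form a basis of $\mathbb Z^j$, so $\Psi_{j+1}(k)$ averages to $\sin^2k_1\int\Psi\,dk$. Letting $\delta\downarrow0$, we arrive at
$$\int\Psi\,\sin^2k_1\,d\nu\le8^j\int\Psi\,dk\int\sin^2k_1\,d\nu\le8^j\,\varepsilon(w)\int\Psi\,dk. \tag{7}$$
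The last inequality uses $\sin^2k_1\le2(1-\cos k_1)$ and Proposition 1.

As before, (7) extends to Borel functions. By symmetry it holds with $\sin^2k_i$ in place of $\sin^2k_1$, for any $i\le j$. Given an arbitrary Borel function $\Phi\ge0$, apply it with $j=d$ to
$$\Psi=\sum_{b\in\{0,\pi\}^d}\Phi(\cdot+b)\ge\Phi .$$
Summing over $i$ proves (a).

### Step 3: The mass at the origin

By (a), outside $\{0,\pi\}^d$ the measure $\nu$ gives no mass to the set $\{\sin k_1=\sin k_2=\sin k_3=0\}$. So (7) with $j=3$ gives
$$\nu\big(\mathbb T^d\setminus\{0,\pi\}^d\big)\le3\cdot8^3\,\varepsilon(w)\int\frac{dk}{\sin^2k_1+\sin^2k_2+\sin^2k_3}=1024\,W\varepsilon(w).$$
Here $W=\int\{1-\frac13\sum_{i\le3}\cos k_i\}^{-1}dk=1.5163\ldots$ is Watson's integral, and $1024\,W<1553$. The remaining atoms satisfy
$$\nu\big(\{0,\pi\}^d\setminus\{0\}\big)\le\sum_{i=1}^d\int\frac{1-\cos k_i}2\,d\nu\le\frac d4\,\varepsilon(w).$$
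Since $\nu$ has total mass one, (b) follows.

### Step 4: The magnetization

The passage from long-range order to magnetization goes back to Griffiths [11]. Here it follows from (3). The case $m=0$ is immediate because $p$ is even and convex, so assume $m>0$.

For $x\in\{0,\dots,R\}^d$, let $c_x=2^{-\#\{i:\,x_i\in\{0,R\}\}}$. Put $\widetilde M=R^{-d}\sum_xc_xs_x$, a convex combination of spins. The product of all reflected copies of $\exp(hR^d\widetilde M^1)$ equals $\exp(h\sum_{x\in T}s_x^1)$. Also, $|p_T(J_\delta,h)-p_T(0,h)|\le\delta$. Applying (3) and taking both limits gives
$$\mathrm E_\mu\exp(hR^d\widetilde M^1)\le\exp\big[R^d\{p(h)-p(0)\}\big]. \tag{8}$$

We have $|\widetilde M|\le1$ and $\mathrm E_\mu|\widetilde M|^2\ge\nu(\{0\})=m^2$. For $0<\eta<m$, it follows that
$$\mu(|\widetilde M|\ge m-\eta)\ge m^2-(m-\eta)^2 .$$
Given its length, $\widetilde M$ has a uniform direction. Thus the event $\widetilde M^1\ge(1-\eta)(m-\eta)$ has probability bounded away from zero, uniformly in $R$. Letting $R\to\infty$ and then $\eta\downarrow0$ in (8) yields $p(h)-p(0)\ge mh$.

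Convexity gives $h\,\mathrm E_{T,0,h}[s_0^1]\ge p_T(0,h)-p_T(0,0)$, which completes the proof. ∎

## B Lemmas

### B.1 Notation

For finite $A\subset\mathbb Z^d$, let $W_A$ be the weight with free boundary conditions. It retains the edge factors, couplings and fields that involve only sites of $A$. Put $p_A(J,h)=|A|^{-1}\log\int W_A\,d\sigma$. For fixed $J$ and $h$, these numbers are bounded uniformly in $A$.

### B.2 Results

With hard constraints, independence of the boundary condition needs an argument. The one below is the reflection argument familiar from symmetric subshifts [6].

**Lemma 1.** *Let $J\in\ell^1$ be even. The limit $p(J,h)=\lim_np_{B_n}(J,h)$ exists and is the same for both frames. Moreover, for either frame:*

*(a) $\limsup_np_{T_n}(J,h)\le p(J,h)$;*

*(b) if $J$ is invariant under the reflections of the frame, then $p_{T_n}(J,h)\to p(J,h)$.*

*Proof.* Fix a box $B_\ell$ of either frame. Its translates tile $\mathbb Z^d$. Hence a large box or torus $A$ of either frame is covered, up to a vanishing fraction of sites, by disjoint translates of $B_\ell$.

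Drop all edge factors that are not inside one translate. This increases the weight because $w\le1$. Dropping the corresponding couplings and fields costs at most $\eta_\ell+o(1)$ per site, where
$$\eta_\ell=|B_\ell|^{-1}\sum_{x\in B_\ell}\ \sum_{z:\,x+z\notin B_\ell}|J(z)|\longrightarrow0\quad\text{as }\ell\to\infty .$$
Thus $\limsup_Ap_A\le p_{B_\ell}+\eta_\ell$. Taking the lower limit in $\ell$ proves the first assertion and (a).

For (b), let $\overline B=\{x:0\le x\cdot u\le n|u|^2\text{ for all }u\in\mathcal F\}$. Let $\Gamma$ be the group of order $2^d$ generated by the reflections of the frame. Every edge of $T_n$ lies in at least one image of $\overline B$ under $\Gamma$. The couplings and fields of these images add up to those of the torus, with a uniform error $o(n^d)$. Since $w\le1$,
$$Z_{T_n}\ge e^{-o(n^d)}\int\prod_{\gamma\in\Gamma}W_{\overline B}\circ\gamma\;d\sigma .$$

If $F$ depends on one closed half of the torus, then
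$$\int F\cdot(F\circ r_u)\,d\sigma\ge\Big(\int F\,d\sigma\Big)^2 .$$
This follows by conditioning on the two fixed planes and applying Jensen's inequality. Using it once for each $u\in\mathcal F$ gives $Z_{T_n}\ge e^{-o(n^d)}(\int W_{\overline B}\,d\sigma)^{2^d}$.

Finally, $\overline B\subset B_{n+1}$ and $w\le1$ imply $W_{\overline B}\ge e^{-o(n^d)}W_{B_{n+1}}$. As $|T_n|=2^d|B_n|$, we get $\liminf_np_{T_n}\ge p(J,h)$. ∎

The next lemma is the standard criterion of [7], adapted to our tori.

**Lemma 2.** *Let $v\in\mathcal F$, and let $J\in\ell^1$ be $v$-positive. Then $\mu_{T_n,J,0}$ is reflection positive for $v$. Every limit point of its two-point function is $v$-positive.*

*Proof.* Write $r=r_v$. Let $T^+$ be the open half $0<x\cdot v<n|v|^2$, and let $J_T$ be the periodization of $J$. No edge joins the two open halves. The weight therefore has the form
$$V\cdot(V\circ r)\,\exp\Big\{2\sum_{x,y\in T^+}J_T(x-ry)\,s_x\cdot s_{ry}\Big\},$$
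where $V$ depends on the closed half.

Let $L$ be the lattice generated by the $2nu$ with $u\ne v$. Then
$$J_T(x-ry)=\sum_{j\in\mathbb Z}\sum_{z\in L}J\big((x+njv)-r(y+njv)+z\big).$$
For fixed $j$, all points $x+njv$ lie on the same side of $v^\perp$. The inner sum is the limit, over large boxes $L'\subset L$, of
$$|L'|^{-1}\sum_{z,z'\in L'}J\big((x+njv+z)-r(y+njv+z')\big).$$
Each of these matrices is positive semidefinite, and hence so is $(J_T(x-ry))_{x,y\in T^+}$.

Expanding the exponential now writes $\mathrm E[F\cdot(F\circ r)]$ as a nonnegative combination of integrals $\int F'\cdot(F'\circ r)\,d\sigma\ge0$. For the last claim, take $F=\sum_xf(x)s_x^i$ with $f$ finitely supported in the half-space, and sum over $i$. ∎

**Lemma 3.** *Let $v\in\mathcal F$, and let $\rho$ be a finite measure on $\mathbb T^d$ whose Fourier transform $G$ is $v$-positive. For all continuous $\pi$-periodic $\Psi\ge0$ and all $\xi\in\mathbb R$,*
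$$\int\Psi(k)\sin^2(k\cdot v)\,d\rho\le4\int\Psi(k-\xi v)\,d\rho .$$

*Proof.* Let $\widehat f(k)=\sum_xf(x)e^{ik\cdot x}$, with $f$ finitely supported in $v^\perp$. Put $c_j=\int|\widehat f|^2e^{ijk\cdot v}d\rho$. For $j,l\ge0$,
$$c_{j+l}=\sum_{x,y}f(x)\overline{f(y)}\,G\big((x+jv)-r_v(y+lv)\big).$$
So $(c_j)$ is a bounded, real, even sequence whose Hankel matrix is positive semidefinite. By the solution of the Hamburger moment problem, $c_j=\int\lambda^{|j|}\,d\tau(\lambda)$ for a finite measure $\tau$ on $[-1,1]$.

The distribution of $t=k\cdot v$ under $|\widehat f|^2\rho$ is therefore a mixture of point masses at $0$ and $\pi$ and of the densities
$$P_\lambda(t)=\frac{1-\lambda^2}{(\lambda-\cos t)^2+\sin^2t},\qquad|\lambda|<1 .$$
The factor $\sin^2t$ removes the point masses. The denominator lies between $\sin^2t$ and $4$, so for all $t,t'$,
$$\sin^2t\,P_\lambda(t)\le1-\lambda^2\le4P_\lambda(t').$$
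Since $\widehat f(k-\xi v)=\widehat f(k)$, the asserted inequality holds for every function $|\widehat f(k)|^2\psi(k\cdot v)$ with $\psi\ge0$ continuous and $2\pi$-periodic.

By a partition of unity and trigonometric approximation, sums of such functions approximate uniformly every nonnegative continuous function of $(k\cdot u\bmod2\pi)_{u\in\mathcal F}$. These coordinates determine $k$ modulo $\pi\mathbb Z^d$, so $\Psi$ is such a function. ∎

## C Proof of Theorem 2

For the upper bound, let $\phi_R(k)=R^{-d}\sum_{x\in\{0,\dots,R-1\}^d}e^{ik\cdot x}$. Then
$$\mathrm E_\mu|M_R-M|^2=\int_{k\ne0}|\phi_R|^2\,d\nu .$$
For even $R$, the function $\phi_R$ vanishes on $\{0,\pi\}^d\setminus\{0\}$. By Theorem 1(a), the punctured $1/R$-neighbourhood of $\{0,\pi\}^d$ has mass $O(R^{2-d})$. Outside it, the density of $\nu$ is $O(R^2)$. Since $|\phi_R|\le1$ and $\int|\phi_R|^2dk=R^{-d}$, the upper bound follows.

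For the lower bound we use Mermin's form of the Bogoliubov inequality [14]. As in [12, 15, 19], singular edges are handled by rotating their clusters rigidly.

*Splitting the weight.* For every $\gamma>0$, there is a smooth $\chi\ge0$ such that $\chi^2\le w$, the weight $w$ is bounded away from zero on $\operatorname{supp}\chi$, and
$$\iint(w-\chi^2)(s\cdot s')\,d\sigma\,d\sigma\le\gamma .$$
To construct it, write $\sqrt w$ as an increasing limit of continuous functions $f_j\ge0$. Then mollify $(f_j-2\eta)_+$, with $j$ large and $\eta$ small.

Given the spins, declare the edges $e=\{x,y\}$ *open* independently, with probability $b_e=(1-\chi^2/w)(s_x\cdot s_y)$. Let $\omega$ be the set of open edges.

Any finite edge set $E$ contains at least $|E|/(d2^d)$ edges that are translates of one another under $2\mathbb Z^d$. Apply (3) with $R=1$ to the corresponding factors $b_e$. The fully reflected product contains $|T|/2^d$ disjoint edges. By (2), its expectation is at most $(e^2\kappa)^{|T|}\gamma^{|T|/2^d}$. Fix $\gamma$ small enough and pass to the limit with Proposition 1. We obtain
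$$\Pr(E\subset\omega)\le(4d)^{-|E|}.$$
Counting paths shows that the radius $\ell_x$ of the open cluster of $x$ satisfies
$$\Pr(\ell_x\ge j)\le2^{-j}. \tag{9}$$

*A local rotation.* Let $\tau:\mathbb Z^d\to[0,1]$ be $1/R$-Lipschitz. Choose it equal to $1$ within distance $R$ of $\{0,\dots,R-1\}^d$ and equal to $0$ beyond distance $2R$. Let $\Lambda$ be its support, and let $\tau_x^\omega$ be the minimum of $\tau$ on the open cluster of $x$. Then $\tau^\omega$ vanishes outside $\Lambda$ and is constant on clusters. Rotate each $s_x$ by the angle $\varphi\tau_x^\omega$ in the plane of the first two components. Write $\partial$ for the derivative at $\varphi=0$.

Condition on the spins outside $\Lambda$ and on the states of the edges that do not meet $\Lambda$. This fixes $M$. Since $\mu$ is a Gibbs measure, the remaining variables have density proportional to $X^2Y$, where
$$X=\prod_{e\notin\omega}\chi_e,\qquad Y=\prod_{e\in\omega}(w_e-\chi_e^2).$$
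The products run over edges meeting $\Lambda$, and a subscript $e=\{x,y\}$ means evaluation at $s_x\cdot s_y$.

Let $\langle\cdot\rangle$ denote integration against $Y\,d\sigma$, followed by summation over the edge states, division by the conditional normalizing constant, and averaging over the conditioning. Thus $\mathrm E F=\langle FX^2\rangle$. The rotation preserves $\sigma$ and $Y$, so $\langle\partial F\rangle=0$ for smooth $F$, already before the last average.

Take $A=M^1M_R^2-M^2M_R^1$, where the superscripts denote components. Then $|A|\le|M_R-M|$. Integration by parts and Cauchy–Schwarz give
$$(\mathrm E\,\partial A)^2=4\langle AX\,\partial X\rangle^2\le4\,\mathrm E|M_R-M|^2\,\big\langle(\partial X)^2\big\rangle. \tag{10}$$
By (9) and the invariance of $\mu$ under translations and $O(N)$,
$$\mathrm E\,\partial A=R^{-d}\sum_{x\in\{0,\dots,R-1\}^d}\mathrm E\big[\tau_x^\omega(M^1s_x^1+M^2s_x^2)\big]=\frac{2m^2}N+O(2^{-R}). \tag{11}$$

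*The cost of the rotation.* From $\langle\partial(X\partial X)\rangle=0$ and the product rule,
$$2\big\langle(\partial X)^2\big\rangle=\big\langle(\partial X)^2-X\partial^2X\big\rangle=\Big\langle\sum_{e\notin\omega}\big\{(\partial\chi_e)^2-\chi_e\partial^2\chi_e\big\}\prod_{f\notin\omega,\,f\ne e}\chi_f^2\Big\rangle .$$
Since $w$ is bounded below on $\operatorname{supp}\chi$, the term in braces is at most $Cw_e(\tau_x^\omega-\tau_y^\omega)^2$ in absolute value. Writing $w_e=\chi_e^2+(w_e-\chi_e^2)$ restores the sum over both states of $e$. Closing an edge can only shrink clusters, so (9) gives
$$\big\langle(\partial X)^2\big\rangle\le C\sum_{e=\{x,y\}}\mathrm E\big(\tau_x^{\omega\setminus e}-\tau_y^{\omega\setminus e}\big)^2\le\frac C{R^2}\sum_{e=\{x,y\}}\mathrm E(1+\ell_x+\ell_y)^2=O(R^{d-2}).$$
Here the sums run over the $O(R^d)$ edges meeting $\Lambda$.

By Assumption 2 and Theorem 1(b), $m>0$. Inserting the last bound and (11) into (10) proves the lower bound. ∎
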